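\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title[The sharp Betti number bound in Kodaira dimension one]
{Non-abelian monopoles and the sharp Betti number bound for
symplectic 4-manifolds with Kodaira dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed, connected, minimal symplectic
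$4$-manifold with canonical class $K$. Unless $M$ is rational or
ruled, the numbers $K\cdot[\omega]$ and $K^2$ are non-negative, and
the Kodaira dimension records which of them vanish (\cite{L1}):
\[
\kappa(M,\omega)=\begin{cases}
0&\text{if $K\cdot[\omega]=0$ and $K^2=0$},\\
1&\text{if $K\cdot[\omega]>0$ and $K^2=0$},\\
2&\text{if $K\cdot[\omega]>0$ and $K^2>0$}.
\end{cases}
\]
A non-minimal manifold inherits $\kappa$ from its minimal model.

Li \cite{L2} and Bauer \cite{B} proved that $b^+\leq 3$ when
$\kappa=0$. This one inequality determines the possible rational
homology types of such manifolds. For a K\"ahler surface it is the
first in a series. If $\kappa\leq 1$ and $[\omega]$ is integral, then
the canonical system is composed of fibers, so
$p_g\leq K\cdot[\omega]+1$. Symplectic manifolds with $\kappa=1$ are
far more varied than elliptic surfaces, and can have any finitely
presented fundamental group (\cite{G}). We show that they obey
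exactly the same bound.

\begin{theorem}\label{main}
Let $(M,\omega)$ be a minimal symplectic $4$-manifold with $\kappa=0$
or $1$. Assume that $[\omega]$ is integral and let
$d=K\cdot[\omega]$. Then
\[
b^+\leq 2d+3 .
\]
Consequently,
\begin{enumerate}
\item the Euler number of $M$ is at most $12d+24-6b_1$,
\item the signature of $M$ is at least $-8d-16+4b_1$, and
\item $b^-+4b_1\leq 10d+19$.
\end{enumerate}
For every $d\geq 0$, equality holds throughout for the elliptic
surface $E(d+2)$.
\end{theorem}

The case $d=0$ is the theorem of Li and Bauer, which was preceded by
\cite{MS} for $b_1=0$ and by \cite{L1} for $b_1\leq 4$. Those proofs,
and the later calculation \cite{Bar}, use the $Pin(2)$ symmetry of a
spin structure. The canonical Spin$^c$ structure has no such symmetry
once $d>0$.

Write $\chi_h=(\chi+\sigma)/4=(1-b_1+b^+)/2$. For $b_1=0$, Theorem
\ref{main} is predicted by the superconformal simple type conjecture
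of Mari\~no, Moore and Peradze \cite{MMP}. That conjecture is derived
in \cite{FKLM} and \cite{FL3} from hypotheses on the gluing of
non-abelian monopoles. It only bounds $\chi_h$, however, and so says
nothing about $b^+$ when $b_1$ is large, for instance when
$\chi=\sigma=0$. Our main point is that the optimal inequality holds
for $b^+$ itself, with no correction involving $b_1$.

The method also applies when $\kappa=2$. We index Spin$^c$ structures
by their difference $E\in H^2(M;\Z)$ from the canonical one, and call
$E$ \emph{basic} if its mod 2 Seiberg-Witten invariant is nonzero.
Following \cite{FKLM}, $M$ is \emph{abundant} if the orthogonal
complement of the basic classes contains a unimodular hyperbolic plane.

\begin{theorem}\label{general}
Let $(M,\omega)$ be a minimal symplectic $4$-manifold with $\kappa=2$
and $b^+>1$. Let $H$ be an integral class which is positive on the
nonzero basic classes, for example $[\omega]$ if it is integral.
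\begin{enumerate}
\item If $M$ is abundant, or if $K^2=1$, then
$b^+\leq 2K^2+2K\cdot H+3$.
\item In every case $b^+\leq 2K^2+2m+3+29\sqrt m$, where
$m=\max(K^2,K\cdot H)$.
\end{enumerate}
\end{theorem}

Equality holds in (1), with $H=K$, for the manifold of \cite{FPS}
with $K^2=1$ and $\chi_h=4$. We expect (1) to be true without any
extra hypothesis, but we have not proved this.

We use the $PU(2)$ monopole cobordism of Pidstrigach and Tyurin
\cite{PT}, Okonek and Teleman \cite{OT}, and Feehan and Leness
\cite{FL1}, \cite{FL2}, and we let the determinant connection range
over the Picard torus. In section \ref{monopoles} we show that the
instanton end of the cobordism, cut down by one cohomology class, has
odd degree over this torus. In section \ref{vanishing} we show that
this degree is even if $b^+$ is too large. The second step is a
Borsuk-Ulam argument for the action of $H^1(M;\Z)/2$ on instantons,
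whose topological part is isolated in section \ref{torus}. This
action was used for parity questions on homology tori by Ruberman and
Saveliev \cite{RS}.

No gluing theorem for monopoles is needed. In its place we prove the
required mod 2 case of the multiplicity conjecture of \cite{FKLM} by
a deformation argument (Proposition \ref{phantom}). A related step
occurs in the recent proof of the simple type conjecture \cite{HLW},
where splittings with vanishing rational classes are removed by
equivariant perturbations.

\begin{corollary}\label{nonminimal}
Every symplectic $4$-manifold with $\kappa=0$ or $1$ and with
$[\omega]$ integral has $b^+\leq 2K\cdot[\omega]+3$. Equality can hold
only if it is minimal.
\end{corollary}

\section{Torus bundles}\label{torus}

Cohomology means \v Cech cohomology, with $\Z_2$ coefficients unless
others are shown, and $H_c$ indicates compact supports. For a manifold
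$W$, possibly non-compact, $[W]$ is its mod 2 fundamental class.

Let $\Lambda$ be a lattice of rank $b$ and put
\[
P=(\Lambda\otimes\R)/\Lambda,\qquad G=\Lambda/2\Lambda,\qquad T=P/G,
\]
where $\lambda\in G$ translates $P$ by $\lambda/2$. A basis of
$\Lambda$ gives bases $\hat y_i$ of $H^1(P;\Z)$ and $y_i$ of
$H^1(T;\Z)$ such that $y_i$ pulls back to $2\hat y_i$. It also gives
linear forms $\alpha_i$ on $G$, which we view as classes in
$H^1(BG)$. The generator
\[
\Pi=y_1\cdots y_b\in H^b(T)
\]
does not depend on the basis.

\begin{definition}\label{admissible}
A compact metrizable $G$-space $N$ is \emph{admissible of dimension
$n$} if it is a disjoint union of invariant subsets $N^\circ$, $N'$
and $S$ with the following properties.
\begin{enumerate}
\item $N^\circ$ is open and is a smooth $G$-manifold of dimension $n$,
$N'$ has dimension at most $n-8$, and $S$ is finite.
\item $G$ acts freely outside $S$, and with stabilizers of order at
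most $2$ on $S$.
\item Either $S$ is empty, or $b\geq 3$ and some nonzero element of
$G$ has no fixed point.
\end{enumerate}
Sets of negative dimension are empty. A nonzero element of $G$ which
has a fixed point is called \emph{singular}.
\end{definition}

For such an $N$ let
\[
Z=(N\times P)/G,\qquad Z^\circ=(N^\circ\times P)/G,\qquad Q=N^\circ/G .
\]
Then $\pi:Z^\circ\to Q$ is a principal $P$-bundle. We pull the $y_i$
and $\Pi$ back by the projection $Z\to T$. The covering
$N\times P\to Z$ is induced from $P\to T$, so $y_i=\alpha_i$ in
$H^1(Z)=H^1_G(N\times P)$. Hence $\Pi\in H^b(Z)$ is the pull back of
$\alpha_1\cdots\alpha_b\in H^b_G(N)$, for any choice of basis.

\begin{lemma}\label{lift}
Let $f$ be a product of $k\geq n-2$ linear forms on $G$. If $S$ is
nonempty, assume that $k>0$ and that $f$ vanishes at every singular
element. Then $f\in H^k_G(N)$ lifts to
$H^k_G(N,N'\cup S)=H^k_c(Q)$.
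\end{lemma}

\begin{proof}
The assumption says that $f$ restricts to zero in $H^k_G(S)$. Since
$H^k_G(N'\cup S,S)=H^k_c(N'/G)=0$, it restricts to zero on $N'\cup S$.
\end{proof}

\begin{lemma}\label{square}
Suppose that the restriction of $c\in H^{b-1}(Z^\circ)$ to each fiber
is Poincar\'e dual to the same nonzero class $\gamma\in H_1(P)=G$.
Then $\beta^2=0$ in $H^2(Q)$ for every linear form $\beta$ with
$\beta(\gamma)=0$.
\end{lemma}

\begin{proof}
The bundle $\pi$ is a product of flat circle bundles with holonomies
$\alpha_i$. So $d_2\hat y_i=\alpha_i^2$ in its spectral sequence. The
class $\sum_i\gamma_i\prod_{k\ne i}\hat y_k$ extends to the total
space and is therefore killed by $d_2$. This gives
$(\gamma_i\alpha_j+\gamma_j\alpha_i)^2=0$ for all $i,j$. The forms
$\gamma_i\alpha_j+\gamma_j\alpha_i$ span the annihilator of $\gamma$,
and squaring is additive.
\end{proof}

Consider a loop in $Q$ with monodromy $g\in G$. The pull back of
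$Z^\circ$ to this loop is a torus $\Theta$. After lifting the
coordinates $g_i$ to integers, we can identify $\Theta$ with
$S^1\times P$ in such a way that
\begin{equation}\label{theta}
y_i=2\hat y_i+g_it\quad\text{in } H^1(\Theta;\Z),
\end{equation}
where $t$ generates $H^1(S^1;\Z)$.

\begin{theorem}\label{parity}
Let $N$ be admissible of dimension $n\leq b+1$. Suppose that
$\nu\in H^2(Z^\circ;\Z)$ and $c\in H^{n-2}(Z^\circ)$ have the following
properties.
\begin{enumerate}
\item[(a)] There is an integral skew-symmetric matrix $(q_{ij})$ such
that on every torus $\Theta$ we have $2\nu=\sum_{i<j}q_{ij}y_iy_j$.
\item[(b)] If $n=b+1$, the restriction of $c$ to each fiber is dual to
the same class $\gamma\in G$, and $\gamma\in\{0,\lambda\}$ for every
singular $\lambda$.
\end{enumerate}
Then $\Pi\in H^b(Z)$ has a lift $x\in H^b_c(Z^\circ)$ with
$\langle x\,\nu\,c,[Z^\circ]\rangle=0$.
\end{theorem}

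\begin{proof}
If $S$ is nonempty, choose the basis so that $(1,\dots,1)$ is not
singular. By Lemma \ref{lift}, $\alpha_1\cdots\alpha_b$ has a lift
$z\in H^b_c(Q)$. Then $x=\pi^*z$ is a lift of $\Pi$. By (a) and
(\ref{theta}),
\begin{equation}\label{nu}
\nu\equiv\sum_{i,j}q_{ij}\,g_i\,t\,\hat y_j\pmod 2\quad\text{on }\Theta .
\end{equation}
In particular $\nu$ vanishes mod 2 on the fibers. If $n\leq b$, then
$z$ is zero or is dual to finitely many points, and we are done.

Suppose $n=b+1$. Now $z$ is dual to a union of loops, and $x$ is dual
to the union of the tori over them. By (\ref{nu}) and (b), a loop with
monodromy $g$ contributes $\beta(g)$, where
$\beta=\sum_{i,j}q_{ij}\gamma_j\alpha_i$. Hence
\begin{equation}\label{loops}
\langle x\,\nu\,c,[Z^\circ]\rangle=\langle z\beta,[Q]\rangle .
\end{equation}
This formula is valid for any basis and any lift $z$. We may assume
$\beta\ne0$. Then $\gamma\neq 0$, and no element other than $\gamma$
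can be singular. Also $\beta(\gamma)=0$, since $q$ is skew-symmetric.

Choose a new basis with $\alpha_b=\beta$. If $S$ is nonempty, require
in addition that $\alpha_1(\gamma)=0$, which is possible because
$b\geq3$. By Lemma \ref{lift}, $\alpha_1\cdots\alpha_{b-1}$ has a lift
$z'\in H^{b-1}_c(Q)$, and we take $z=z'\beta$. Then (\ref{loops})
equals $\langle z'\beta^2,[Q]\rangle$, which is zero by Lemma
\ref{square}.
\end{proof}

\section{Non-abelian monopoles and link invariants}\label{monopoles}

In this section and the next, $M$ is any closed connected oriented
smooth $4$-manifold with $b^+>1$. We fix a Spin$^c$ structure
$\mathfrak s$ such that $K=-c_1(\mathfrak s)$ has
$K^2=2\chi+3\sigma$.

\subsection{Test classes}

For $E\in H^2(M;\Z)$, the Seiberg-Witten moduli space of
$\mathfrak s+E$ has dimension $E^2-K\cdot E$. It defines a mod 2
homology class $SW(E)$ in the space ${\mathcal B}_E$ of gauge
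equivalence classes of configurations with nonzero spinor. We call $E$
basic if $SW(E)\neq0$. For $L\in H^2(M;\Z)$ let
\[
\Delta(L)=\tfrac12(L^2+K\cdot L)+\chi_h+1\in\Z .
\]
From now on $\Lambda=H^1(M;\Z)$ and $b=b_1$. Elements of $G$, and more
generally of $H^1(M;\Z_2)$, are regarded as flat real line bundles.

\begin{definition}\label{test}
We call $L$ a \emph{test class} if the following hold.
\begin{enumerate}
\item The class $0$ is basic, and $E^2<E\cdot L$ for every other basic
class $E$.
\item $\Delta(L)=0$, and $L\cdot h_0$ is odd for some integral class
$h_0$.
\item Either $b^+(M;\lambda)>0$ for every nontrivial flat real line
bundle $\lambda$; or $\chi=\sigma=0$ and there is a nonzero
$\lambda_0\in G$ such that the pull back of $L$ to the associated
double cover is not divisible by $2$ modulo torsion.
\end{enumerate}
\end{definition}

\begin{remark}\label{twisted}
For nontrivial $\lambda$ the index theorem gives
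\[
b^+(M;\lambda)-b_1(M;\lambda)=2\chi_h,\qquad
b^+(M;\lambda)-b^-(M;\lambda)=\sigma .
\]
Since $K^2=8\chi_h+\sigma$, the first alternative in (3) holds
whenever $K^2\geq0$ and $(\chi,\sigma)\neq(0,0)$. It is preserved by
blowing up.
\end{remark}

Our goal is the following inequality, whose proof ends in section
\ref{vanishing}.

\begin{theorem}\label{gauge}
If $L$ is a test class, then $b^+\leq 2K\cdot L+3$.
\end{theorem}

Fix a test class $L$. To exclude flat connections we blow up once, as
in \cite{MM}. Let $X=M\#\overline{{\mathbb C}P}{}^2$, with exceptional
class $e$, and put
\[
K_X=K+e,\qquad L_X=L+e,\qquad h=h_0+(L\cdot h_0)e .
\]
Then $L_X\cdot h=0$ and $e\cdot h$ is odd. By the blow up formula
(\cite{FS}, \cite{OS}), $0$ and $e$ are basic on $X$, and $E+ke$ can be
basic only if $E$ is basic on $M$. Since
\[
(E+ke)^2-(E+ke)\cdot L_X=E^2-E\cdot L-k^2+k,
\]
we obtain
\begin{equation}\label{onlytwo}
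\text{the only basic classes $E$ of $X$ with $E^2\geq E\cdot L_X$ are
$0$ and $e$.}
\end{equation}

\subsection{The equations}

Let $S^\pm$ be the spinor bundles on $X$, with $c_1(S^+)=-K_X$. For
$l\geq0$ let $\cE_l$ be the Hermitian bundle of rank $2$ with
$c_1=L_X$ and $c_2=-l$. We call $l$ the \emph{level}. Since
$L_X\cdot e$ is odd, $\cE_l$ has no projectively flat connection.

By the generic metrics theorem (\cite[\S4.3]{DK}, \cite[\S2(i)]{KM}),
we can choose the metric so that the projectively anti-self-dual
connections on all the $\cE_l$ have the following properties. None of
them is reducible. Each is regular, except possibly when its adjoint
connection preserves a real line bundle $\lambda$. This can happen only
if $b^+(X;\lambda)=0$.

Fix $r>4$, and let $\zeta$ be the curvature of a smooth connection on
the determinant line bundle. A configuration is a pair $(A,\psi)$ of
class $L^r_1$, where $A$ is a unitary connection on $\cE_l$ with
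$\operatorname{tr}F_A=\zeta$ and $\psi$ is a section of
$S^+\otimes\cE_l$. We divide by the full $U(2)$ gauge group
${\mathcal G}$. The equations are
\begin{equation}\label{equations}
D_A\psi=\xi,\qquad (F_A^+)_0=\mu(\psi)+\eta .
\end{equation}
Here the subscript denotes the trace-free part. The term $\mu(\psi)$
corresponds under Clifford multiplication to the part of $\psi\psi^*$
which is trace-free in both factors. It satisfies
$\langle\mu(\psi)\cdot\psi,\psi\rangle\geq c_0|\psi|^4$ with $c_0>0$
(\cite{FL1}). The terms $\xi$ and $\eta$ are holonomy perturbations, in
the spirit of \cite{D}, \cite{FL1} and \cite{K}, which we now define.

Take a smooth isotopy $\varphi_t$ of $X$ starting at the identity, and
a smooth section $f$ of $(S^+)^*$ with $|f|\leq1$. For $x\in X$,
evaluate $f(\psi)/\sqrt{1+|\psi|^2}$ at $\varphi_1(x)$ and transport it
back to $x$ along the path $\varphi_t(x)$ using $A$. This defines a
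section $s$ of $\cE_l$ with $|s|\leq1$. It is a gauge equivariant
function of $(A,\psi)$, which is smooth in the $C^0$ topology with
bounded derivatives of each order.

Let $s_1,s_2,\dots$ arise from a countable $C^1$-dense set of pairs
$(\varphi_t,f)$. Their values at any point span the fiber of the
smallest parallel subbundle $\cE_\psi$ for which $\psi$ is a section
of $S^+\otimes\cE_\psi$. Put
\[
\xi=\sum_i\xi_i\otimes s_i,\qquad
\eta=\sum_{i,j}(\eta_{ij}\otimes s_is_j^*)_{\mathfrak{su}(\cE_l)} ,
\]
where $\xi_i\in L^r(S^-)$ and the $\eta_{ij}$ are complex self-dual
forms of class $L^r$. The sequences $p=(\xi_i,\eta_{ij})$ with
$\sum C_i\|\xi_i\|+\sum C_iC_j\|\eta_{ij}\|<\infty$ form a separable
Banach space $\cP$. Here $C_i\geq1$ bounds the first $i$ derivatives of
$s_i$.

A configuration is of one of three types, according to the rank of
$\cE_\psi$. In rank $0$ the spinor vanishes. In rank $1$ we have a
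parallel splitting $\cE_l=\cE_\psi\oplus\cE_\psi^\perp$, and we call the
configuration \emph{$E$-reducible}, where $E=c_1(\cE_\psi)$. Its level
is then $E^2-E\cdot L_X$. In rank $2$ we call it \emph{irreducible},
and its stabilizer is trivial. For $p=0$, the equations for an
$E$-reducible configuration are perturbed Seiberg-Witten equations for
the class $E$.

\begin{lemma}\label{perturbation}
The perturbations have the following properties.
\begin{enumerate}
\item $(\xi,\eta)$ is a smooth map to $L^r$, whose derivative in
$(A,\psi)$ is compact. It is bounded pointwise by a constant times
$\Gamma_p=\sum|\xi_i|+\sum|\eta_{ij}|\in L^r$.
\item Both terms vanish when $\psi=0$, and $\eta$ does so to second
order.
\item At an irreducible configuration, the linear map
$p\mapsto(\xi,\eta)$ is onto the whole $L^r$ target. At an
$E$-reducible one, it is onto the target of the Seiberg-Witten
equations. In both cases it locally has a continuous family of right
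inverses.
\item If configurations converge in $C^0_{loc}$ outside a finite set,
and the parameters converge in $\cP$, then $(\xi,\eta)$ converges in
$L^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1) and (2) follow from the formulas and the compactness of
$L^r_1\subset C^0$. For (3), finitely many $s_i$ span $\cE_\psi$ at
every point, and the products $s_is_j^*$ then span its endomorphisms.
So we can solve for the coefficients pointwise. For (4), the points $x$
whose path $\varphi_t(x)$ meets the finite set lie on finitely many
curves. Thus each $s_i$ converges almost everywhere, and dominated
convergence applies.
\end{proof}

\subsection{Compactness and transversality}

\begin{proposition}\label{compact}
Let $p_i\to p$, and let $(A_i,\psi_i)$ be solutions at level $l$ with
parameters $p_i$. After gauge transformations, a subsequence converges
in $L^r_{1,loc}$ outside a finite set to a solution at some level
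$l'\geq l$. If $l'=l$, the convergence holds on all of $X$. For $p$ in a
bounded set, only finitely many levels carry solutions.
\end{proposition}

\begin{proof}
We first bound the spinor of a solution. For $k\geq0$ let
$\rho=(1-k/|\psi|)_+$ and $\phi=\rho\psi$. Separating the radial and
angular parts of $\nabla\psi$ shows that
$\langle\nabla\psi,\nabla\phi\rangle\geq|\nabla\phi|^2$. Apply the
Weitzenb\"ock formula to
$\int\langle D_A\psi,D_A\phi\rangle=\int\langle\xi,D_A\phi\rangle$. We
get
\[
\int\big(|\nabla\phi|^2+c_0\rho|\psi|^4\big)\leq
C\int\big(\Gamma_p|\nabla\phi|+(1+\Gamma_p)\rho|\psi|^2\big),
\]
and hence
\[
\int\big(|\nabla\phi|^2+\rho|\psi|^4\big)\leq
C\int_{|\psi|>k}(1+\Gamma_p^2).
\]
The case $k=0$ bounds $\psi$ in $L^4$. So the volume $v(k)$ of
$\{|\psi|>k\}$ is uniformly small for large $k$. For such $k$ and for
$k'>k$, the Kato, Sobolev and H\"older inequalities give
\[
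(k'-k)^4\,v(k')\leq C\,v(k)^{2-4/r}.
\]
The exponent exceeds $1$, so De Giorgi iteration bounds $\sup|\psi|$ in
terms of $\|p\|$.

It follows that $F_A^+$ is bounded in $L^r$. The Chern-Weil formula then
bounds both $\|F_A\|_{L^2}$ and $l$.

The rest is Uhlenbeck's argument, as applied to perturbed instantons
in \cite{K}. Outside the finitely many points where energy
concentrates, local Coulomb gauges \cite{U1} give $L^r_1$ bounds. We
obtain $C^0_{loc}$ convergence, which Lemma \ref{perturbation}(4)
improves to $L^r_{1,loc}$ convergence. The limit connection has finite
energy, so it extends over the missing points in $L^2_1$ by \cite{U2}.
The extension is $L^r_1$ in Coulomb gauge, because $F^+\in L^r$. The
limit spinor is bounded. It therefore solves the Dirac equation weakly
across these points, and is also $L^r_1$. Finally, $F^+$ does not
concentrate, so any loss of energy lowers $c_2$.
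\end{proof}

As in \cite[\S4.4]{DK}, the ideal solutions form a compact metrizable
space. We forget the positions of the bubbles. This is a closed
equivalence relation, since limits outside finite sets are unique up
to gauge. The quotient $\cM$ is thus compact and metrizable. As a set it
is the union of the moduli spaces at all levels. Each level has its
usual topology, and level $0$ is open.

The connections on the determinant line bundle with curvature $\zeta$
form a torus modulo gauge. Twisting $A$ by a flat connection in $P$
twists $\det A$ by its square, so we identify this torus with $T=P/G$.
We obtain a continuous map
\[
\tau:\cM\to T,\qquad (A,\psi)\mapsto\det A .
\]

Separating the three types, we write
\[
\cM=\cM^*\sqcup Z\sqcup\coprod_ED_E ,
\]
where $\cM^*$ is the irreducible part, $Z$ is the set where $\psi=0$,
and $D_E$ is the $E$-reducible part. By Lemma \ref{perturbation}(2), $Z$
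consists of the projectively anti-self-dual connections, whatever $p$
is. It is compact.

Each $D_E$ is compact as well. Indeed, abelian connections do not
bubble, and the spinor cannot tend to zero because $Z$ contains no
reducible connection. The energy bound leaves only finitely many $D_E$
nonempty. All of this remains true when $p$ ranges over a compact set.

At level $l$, the instanton moduli space with fixed determinant has
expected dimension $-2L_X^2-6\chi_h-8l$. The Dirac operator has complex
index $2\chi_h+\frac12(L_X^2-K_X\cdot L_X)+l$. Since $\Delta(L)=0$, these
numbers are
\begin{equation}\label{dimension}
n-8l\quad\text{and}\quad 2-\frac n2+l,\qquad\text{where}\quad
n=2K\cdot L+6-2\chi_h .
\end{equation}
The determinant and the central circle together contribute $b-1$. So
level $l$ of $\cM^*$ has expected dimension $b+3-6l$.

By Lemma \ref{perturbation}(3), the irreducible solutions at a given
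level, for all $p$ together, form a Banach manifold. So do the
$E$-reducible ones, and we call this manifold $\cR_E$. The Sard-Smale
theorem lets us fix $(\theta,p)\in T\times\cP$ such that all irreducible
solutions with parameter $p$ are regular, and $(\theta,p)$ is a regular
value of each projection $\cR_E\to T\times\cP$.

The fiber $M_E=D_E\cap\tau^{-1}(\theta)$ is then a closed manifold in
${\mathcal B}_E$. Scaling $p$ to zero is a deformation to the
Seiberg-Witten equations, with compact solution set and no zero
spinors. Hence $M_E$ represents $SW(E)$.

\subsection{Link invariants}

Let $Y$ be level $0$ of $\cM^*$. It is a manifold of dimension $b+3$,
and its complement in $\cM^*$ has dimension at most $b-3$. Therefore
$H^{b+1}_c(\cM^*)=H^{b+1}_c(Y)$.

Let ${\mathbb E}$ be the universal ${\mathcal G}$-equivariant bundle at
level $0$. Consider the integral equivariant class of degree two
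\[
\nu=c_2({\mathbb E})/h .
\]
Since ${\mathcal G}$ acts freely over $Y$, it gives a class on $Y$.

\begin{definition}
Let $D$ be $Z$ or one of the $D_E$, and let
$\delta:H^b(D)\to H^{b+1}_c(\cM^*)$ be the connecting homomorphism. The
\emph{link invariant} of $D$ is
\[
I(D)=\langle\delta(\tau^*\Pi|_D)\cup\nu,[Y]\rangle\in\Z_2 .
\]
\end{definition}

The class $\tau^*\Pi$ is defined on all of $\cM$. So exactness gives
\begin{equation}\label{sum}
I(Z)+\sum_EI(D_E)=0 .
\end{equation}

The next statement holds at every level.

\begin{proposition}\label{phantom}
If $E$ is not basic, then $I(D_E)=0$.
\end{proposition}

\begin{proof}
We enlarge the family of equations until $M_E$ becomes a boundary.

{\bf Step 1}. The $E$-reducible configurations modulo gauge form the
space ${\mathcal B}_E\times T$. The equations are affine in $p$. So by
Lemma \ref{perturbation}(3), the projection
$\cR_E\to{\mathcal B}_E\times T$ is a bundle of affine spaces, and hence
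a homotopy equivalence. Since $SW(E)=0$, the cycle $M_E$ bounds a
finite chain in $\cR_E$.

{\bf Step 2}. The projection $\cR_E\to\cP$ is Fredholm. Thus there is a
finite dimensional subspace $\cP_1$ such that $\cR_E\to\cP/\cP_1$ is a
submersion near the chain. Approximate the image of the chain in $\cP$,
keeping its boundary at $p$, by a chain in $p+\cP_2$, where
$\cP_2\supset\cP_1$ is finite dimensional. This small deformation can be
lifted through the submersion. So $M_E$ bounds in the part of the
preimage of $p+\cP_2$ where the projection is transverse to $p+\cP_2$.

This property persists under small changes of the linear inclusion
$\Phi:\cP_2\to\cP$. The map $(\Phi,w)\mapsto p+\Phi w$ is a submersion
for $w\neq0$, and the irreducible solutions at $p$ are regular. We can
therefore choose $\Phi$ so that the irreducible solutions with
parameters $p+\Phi w$ are regular as a family, at every level.

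{\bf Step 3}. Let $k=\dim\cP_2$. Write $\hat\cM^*$, $\hat Y$ and
$\hat D$ for the versions of $\cM^*$, $Y$ and $D_E$ parametrized by
$w\in\cP_2$. As before,
$H^{b+k+1}_c(\hat\cM^*)=H^{b+k+1}_c(\hat Y)$. The map
$(\tau,w):\hat D\to T\times\cP_2$ is proper, so the class of a point
pulls back to a class $\hat\Pi\in H^{b+k}_c(\hat D)$.

Cup product with the Thom class of $0\in\cP_2$ maps the compactly
supported cohomology of each fiber over $w=0$ to that of the total
space. It commutes with $\delta$ and takes $\tau^*\Pi|_{D_E}$ to
$\hat\Pi$. For $Y\subset\hat Y$ it is the Gysin map. Hence
\[
I(D_E)=\langle\delta\hat\Pi\cup\nu,[\hat Y]\rangle .
\]
But $\hat\Pi$ is the extension by zero of the Poincar\'e dual of $M_E$
in the open subset of $\hat D$ which is cut out transversally. By Step
2 this class is zero.
\end{proof}

At level $0$ the links have the usual description (compare
\cite{FL2}). Let $U$ be an open subset of $Z$ or of some $D_E$, lying at
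level $0$, whose points are regular among solutions of the same type.
Suppose that $U$ parametrizes a smooth family of representatives. The
stabilizer of each is a circle, consisting of the scalars on $\cE_0$ or
on $\cE_\psi^\perp$ respectively. It acts with weight one on the normal
directions. The normal part of the linearized equations is thus a
family ${\mathcal D}$ of complex Fredholm operators, of some index $j$.
Let $u$ be the Chern class of the circle action.

\begin{lemma}\label{link}
For $k\geq0$ and $x\in H^{b+2-2k}_c(U)$ we have
\[
\langle\delta x\cup u^k,[Y]\rangle=
\langle x\cup c_{k+1-j}(-\Ind{\mathcal D}),[U]\rangle .
\]
\end{lemma}

\begin{proof}
Shrink $U$ to a relatively compact set carrying $x$. The Kuranishi
model provides complex bundles $W_0$ and $W_1$ over $U$ with
$W_0-W_1=\Ind{\mathcal D}$. It identifies a neighborhood of $U$ in $\cM$
with the circle quotient of the zero set of an equivariant map from a
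disk bundle of $W_0$ to $W_1$. At a generic small radius, this zero set
gives the zero set of a transverse section of
$W_1\otimes{\mathcal O}(1)$ over the projective bundle of $W_0$. The left
side is the value of $xu^k$ on it. Integration along the projective
fibers gives the right side.
\end{proof}

\begin{proposition}\label{odd}
$I(Z)=1$.
\end{proposition}

\begin{proof}
By (\ref{onlytwo}), (\ref{sum}) and Proposition \ref{phantom}, we have
$I(Z)=I(D_0)+I(D_e)$. For $E=0$ or $e$, the set $D_E$ lies at level
$0$, and $M_E$ consists of an odd number of points. Near each of them
$\tau$ is a diffeomorphism from $D_E$ to an open set of $T$. So
$\tau^*\Pi$ is a sum of point classes in small balls.

Apply Lemma \ref{link} to these balls. Here $j=2$, since
$\dim Y=b+3$. On each ball
$c_2({\mathbb E})=E\,(L_X-E+u)$, so $\nu=(E\cdot h)u$. Thus
$I(D_E)=E\cdot h$ mod $2$. This is $0$ for $E=0$ and $1$ for $E=e$.
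\end{proof}

\section{Vanishing of the instanton link invariant}\label{vanishing}

In this section we apply Theorem \ref{parity} to $Z$. Let $N$ be the
space of projectively anti-self-dual connections at all levels with a
fixed determinant, modulo gauge transformations of determinant one. It
is topologized in the same way as $\cM$. The group $G$ acts on $N$ by
tensor product. Twisting by flat connections identifies $Z$ with
$(N\times P)/G$, and $\tau$ with the projection to $T$.

\begin{lemma}\label{N}
The $G$-space $N$ is admissible of dimension $n$.
\end{lemma}

\begin{proof}
Let $S$ consist of the connections whose adjoint connection preserves a
real line bundle $\lambda$. This line bundle is unique because the
adjoint connection is not flat. It is nontrivial because the connection
is irreducible.

If a nonzero $\lambda\in G$ fixes $A$, then
$\mathfrak{su}(\cE_l)\otimes\lambda$ has a parallel section. So
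$A\in S$, with line bundle $\lambda$. This proves condition (2) of
Definition \ref{admissible}. Let $N^\circ$ be level $0$ of
$N\setminus S$, and let $N'$ be the rest of $N\setminus S$. These have
the required dimensions by (\ref{dimension}) and the choice of metric.

Suppose $A\in S$, with line bundle $\lambda$. Then $b^+(M;\lambda)=0$,
so we are in the second alternative of Definition \ref{test}(3). In
particular $b=b^++1\geq3$. Remark \ref{twisted} gives
$b_1(M;\lambda)=b^-(M;\lambda)=0$. The adjoint connection is a sum of
$\lambda$ and an anti-self-dual $O(2)$ connection. As
$b_1(X;\lambda)=0$, it is determined up to finite ambiguity by its
twisted Euler class. This class has bounded square in a negative
definite lattice. Hence $S$ is finite.

On the double cover of $X$ given by $\lambda$, the Euler class becomes
an anti-invariant integral class, congruent mod 2 to the pull back of
$L_X$. Its component on the double cover of $M$ is torsion, because
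$b_2(M;\lambda)=0$. So the pull back of $L$ is divisible by $2$ modulo
torsion, and $\lambda\neq\lambda_0$. Therefore $\lambda_0$ has no fixed
point.
\end{proof}

We next construct the classes $\nu$ and $c$ on $Z^\circ$. The set
$Y\cup Z^\circ$ is open in $\cM$, and its stabilizers are trivial or
equal to the central circle. The restriction of $\nu$ to the central
circle is $(L_X\cdot h)u=0$. As the stabilizers are connected, $\nu$
descends to a class in $H^2(Y\cup Z^\circ;\Z)$. The manifold $Z^\circ$
has dimension $n+b$. By Poincar\'e duality there is a unique
$c\in H^{n-2}(Z^\circ)$ such that
\[
\langle\delta x',[Y]\rangle=\langle x'c,[Z^\circ]\rangle
\quad\text{for all }x'\in H^{b+2}_c(Z^\circ).
\]
Since $\delta x\cup\nu=\delta(x\nu)$, every lift $x\in H^b_c(Z^\circ)$
of $\Pi$ satisfies
\begin{equation}\label{IZ}
I(Z)=\langle x\,\nu\,c,[Z^\circ]\rangle .
\end{equation}

\begin{lemma}\label{ab}
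The classes $\nu$ and $c$ have properties (a) and (b) of Theorem
\ref{parity}.
\end{lemma}

\begin{proof}
We have
$4c_2({\mathbb E})=c_1({\mathbb E})^2-p_1(\mathfrak{su}({\mathbb E}))$.
Twisting does not change the adjoint connection. So
$p_1(\mathfrak{su}({\mathbb E}))/h$ is rationally pulled back from $Q$,
and it vanishes on each torus $\Theta$. Let $x_1,\dots,x_b$ be the basis
of $\Lambda$. The mixed K\"unneth component of $c_1({\mathbb E})$ is
$\sum x_iy_i$, up to sign. Since $L_X\cdot h=0$,
\[
c_1({\mathbb E})^2/h=-2\sum_{i<j}\langle x_ix_j,h\rangle\,y_iy_j .
\]
The integral cohomology of $\Theta$ is torsion free, so (a) holds with
$q_{ij}=-\langle x_ix_j,h\rangle$.

Now apply Lemma \ref{link}, with $k=0$, to the preimage of a ball in
$Q$. The normal operator is a compact perturbation of the Dirac
operator, and its index is $2-n/2$. So the restriction of $c$ to the
fiber through $A$ is the reduction of $c_{n/2-1}(-\Ind)$, where $\Ind$ is
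the index of $D_A$ twisted by the flat connections in $P$. By the index
theorem for families, this Chern class depends neither on $A$ nor on
the level of $A$. When $n=b+1$, let $\gamma$ be the reduction of its
Poincar\'e dual.

Suppose $\lambda$ is singular, and compute the Chern class with a
connection $A$ fixed by $\lambda$. Choose the basis so that $x_1$
reduces to $\lambda$, and let $\Lambda'$ be the lattice generated by
$x_1/2,x_2,\dots,x_b$. On the family of twists of $A$ parametrized by
$\Lambda\otimes\R$, translation by each of these generators is realized
by a gauge transformation. These commute, since all but the first are
scalar. So the family descends to
$P/\lambda=(\Lambda\otimes\R)/\Lambda'$, and the Chern class is pulled
back from there. Its dual is then a transfer, and lies in
$2\Lambda'=2\Lambda+\Z x_1$. Hence $\gamma\in\{0,\lambda\}$.
\end{proof}

\begin{theorem}\label{even}
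If $b^+\geq 2K\cdot L+4$, then $I(Z)=0$.
\end{theorem}

\begin{proof}
By (\ref{dimension}), the assumption says that
\[
b+1=b^++2-2\chi_h\geq 2K\cdot L+6-2\chi_h=n .
\]
Lemmas \ref{N} and \ref{ab} allow us to apply Theorem \ref{parity}, and
we conclude by (\ref{IZ}).
\end{proof}

Proposition \ref{odd} and Theorem \ref{even} together prove Theorem
\ref{gauge}.

\section{Proofs of Theorems \ref{main} and \ref{general}}

We take $\mathfrak s$ to be the canonical Spin$^c$ structure, and begin
with the symplectic facts that we need. A $J$-curve is allowed to be
empty, to be reducible, and to have multiple components.

\begin{lemma}\label{fact}
Let $(M,\omega)$ be a symplectic $4$-manifold with $b^+>1$.
\begin{enumerate}
\item The classes $0$ and $K$ are basic. If $E$ is basic, then $E$ and
$K-E$ are represented by $J$-curves for every compatible $J$. In
particular $E\cdot[\omega]>0$ unless $E=0$.
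\item If $M$ is minimal and $J$ is generic, then any two $J$-curves have
non-negative intersection number. Moreover, an irreducible $J$-curve $C$
with $C^2=K\cdot C=0$ is an embedded torus.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is due to Taubes \cite{T1}, \cite{T2}. His existence theorem
needs only that the perturbed equations have solutions, and charge
conjugation exchanges $E$ with $K-E$.

For generic $J$, an irreducible curve $C$ of geometric genus $g$ has
$K\cdot C\leq g-1$. It also has $C^2+K\cdot C\geq2g-2$, with equality only
if it is embedded (\cite{McS}). So $C^2\geq0$ unless $C$ is an
exceptional sphere. Both claims in (2) follow, the first by positivity
of intersections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $b^+>1$. By \cite{L2} and \cite{B}, or by Remark
\ref{zero} below, we may also assume $\kappa=1$.

{\bf Canonical tori}. Choose $J$ generic, and consider the following
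property.
\begin{quote}
$(*)$ $K^2=0$, and each irreducible component of a $J$-curve whose real
class is a multiple of $K$ is an embedded torus of square zero.
\end{quote}
It holds for $M$. Indeed, by Lemma \ref{fact} every such component $C$
has $K\cdot C\geq0$. So $K^2=0$ forces $K\cdot C=0$, and then $C^2=0$.
Property $(*)$ passes to finite covers, as we see by pushing curves
forward.

Whenever $(*)$ holds, we call these components \emph{canonical tori}.
They are orthogonal to $K$ by adjunction, and hence to each other by
positivity. Let $V$ be the smallest primitive subgroup of
$H_2(M;\Z)/\mathrm{Tor}$ containing them. It is isotropic, and it
contains $K$ and all basic classes.

{\bf A least counterexample}. Suppose the bound on $b^+$ fails. Consider
all quadruples $(M,\omega,J,C)$ such that $(*)$ holds, $C$ is a canonical
torus, $\omega$ takes integer values on $V$, and
$b^+>2K\cdot[\omega]+3$. Choose one for which the positive integer
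$\omega(C)$ is least.

Let $a>0$ generate $\omega(V)$, and choose $F\in V$ with $\omega(F)=a$.
By unimodularity there is an integral class $L$ with
$L\cdot v=\omega(v)/a$ for all $v\in V$. In particular $L\cdot F=1$.
Adding $F$ to $L$ preserves these properties and raises $\Delta(L)$ by
one. So we can arrange that $\Delta(L)=0$. A nonzero basic class has
$E^2=0<E\cdot L$. Thus conditions (1) and (2) of Definition \ref{test}
hold.

By Remark \ref{twisted}, condition (3) needs to be checked only when
$\chi=\sigma=0$. In that case $b_1=b^++1>2$, so some nonzero
$\lambda_0\in G$ is trivial on $C$. Let $f:\tilde M\to M$ be its double
cover, and let $\tilde C$ be a lift of $C$. Suppose that $f^*L$ is
divisible by $2$ modulo torsion. Then $\tilde\omega=\frac12f^*\omega$
takes integer values on the corresponding group $\tilde V$, because
$f_*\tilde V\subset V$. Moreover,
\[
\tilde K\cdot[\tilde\omega]=K\cdot[\omega],\qquad
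b^+(\tilde M)\geq b^+(M),\qquad
\tilde\omega(\tilde C)=\tfrac12\omega(C).
\]
This contradicts the choice of our quadruple. So (3) holds, and $L$ is a
test class. Theorem \ref{gauge} now gives
\[
b^+\leq2K\cdot L+3\leq2K\cdot[\omega]+3,
\]
a contradiction.

{\bf The other bounds}. The relation $2\chi+3\sigma=0$ gives
\[
\chi=6(1-b_1+b^+),\qquad \sigma=-4(1-b_1+b^+),\qquad b^-+4b_1=5b^++4 .
\]
Substituting $b^+\leq2d+3$ yields (1), (2) and (3).

{\bf Equality}. Realize $E(d+2)$ with a section $\Sigma$ and irreducible
fibers $F$. Then $K=dF$, and $\Sigma+kF$ is a K\"ahler class for large
$k$. Its product with $K$ is $d$, while $b^+=2d+3$ and $b_1=0$.
\end{proof}

\begin{remark}\label{zero}
Theorem \ref{gauge} also covers $\kappa=0$. If $b^+>1$, then Lemma
\ref{fact} shows that $K=0$ and that $0$ is the only basic class. The
intersection form is even, and it is indefinite by \cite{D}. So there
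is a primitive class $L$ with $L^2=-2-2\chi_h$. When $\chi_h=0$, the pull
back of $L$ to a double cover has square $-4$. It is not divisible by
$2$, since the cover has even intersection form. Thus $L$ is a test
class, and $b^+\leq3$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemma \ref{fact}, any two basic classes satisfy
$0\leq E\cdot E'\leq E\cdot K$. As the moduli spaces have non-negative
dimension, it follows that $E^2=E\cdot K$. So condition (1) of
Definition \ref{test} says that $L-K$ is positive on the nonzero basic
classes. Condition (3) holds by Remark \ref{twisted}. Note also that a
basic class orthogonal to $K$ is orthogonal to all basic classes.

{\bf The abundant case}. Let $v,v'$ be a standard basis of a hyperbolic
plane orthogonal to the basic classes. Replace the component of $K+H$ in
this plane by $v+jv'$, and call the result $L$. There is an integer $j$
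for which $\Delta(L)=0$. Since $L\cdot v'=1$, this $L$ is a test class,
and $K\cdot L=K^2+K\cdot H$.

{\bf The case $K^2=1$}. The lattice $K^\perp$ is even and unimodular.
Every basic class is $E$ or $K-E$ for some basic $E\in K^\perp$. If the
only such $E$ is $0$, then $M$ is abundant, because $K^\perp$ is
indefinite by \cite{D}.

Otherwise, let $V\subset K^\perp$ be the smallest primitive subgroup
containing these classes $E$. It is isotropic. Let $a>0$ generate
$H\cdot V$, and choose $L_0\in K^\perp$ equal to $H/a$ on $V$. Then
$L=(1+K\cdot H)K+L_0$ satisfies condition (1), and
$K\cdot L=1+K\cdot H$. There is an $F\in V$ with $L\cdot F=1$, and adding
a multiple of $F$ makes $L$ a test class.

{\bf The general case}. Suppose that $L$ satisfies condition (1) and that
$\Delta=\Delta(L)\geq0$. By Gauss's theorem on triangular numbers,
$\Delta=\sum_{i=1}^3j_i(j_i-1)/2$ with $j_i\geq1$. Blow up four times. By
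the blow up formula, $L-j_1e_1-j_2e_2-j_3e_3-e_4$ is a test class. Its
product with the canonical class is $K\cdot L+j_1+j_2+j_3+1$. Since
$\sum(2j_i-1)^2=8\Delta+3$, Theorem \ref{gauge} gives
\begin{equation}\label{defect}
b^+\leq2K\cdot L+8+\sqrt{24\Delta+9}.
\end{equation}

If some nonzero basic class $E$ is orthogonal to $K$, take $L=K+H+jE$.
We can choose $j$ so that $0\leq\Delta<E\cdot H\leq K\cdot H$. Then
(\ref{defect}) implies the assertion.

Otherwise, write $k=K^2$ and take $L=jK$, where $j\geq2$ is least with
$\Delta\geq0$. If $j\geq3$, then $\Delta((j-1)K)<0$. This gives
$\Delta<jk$ and
\[
b^+\geq\sigma=k-8\chi_h>4j(j-1)k+8\geq8jk+8,
\]
contrary to (\ref{defect}). Hence $j=2$, and
$\Delta=3k+\chi_h+1\leq3k+(b^++3)/2$. Solving (\ref{defect}) for $b^+$,
we find
\[
b^+\leq4k+14+\sqrt{120k+177}\leq4k+3+29\sqrt k . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonminimal}]
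Blowing down an exceptional sphere preserves $b^+$ and the integrality
of $[\omega]$. It lowers $K\cdot[\omega]$ by the area of the sphere. Now
apply Theorem \ref{main} to the minimal model.
\end{proof}

\begin{remark}
The bound on $b^+$ in Theorem \ref{main} is optimal for every $d$, and so
are the resulting bounds on $b^-$, $\chi$ and $\sigma$ in terms of $d$.
We do not claim this for the bound on $b_1$ in (3) when $d>0$. The
products $T^2\times\Sigma_g$ have $b_1=d+4$.
\end{remark}

\end{document}
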